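\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Wh}{\mathrm{Wh}}

\begin{document}

\title{Rational parametrised spectra and the non-functoriality\\ of the Becker--Gottlieb transfer}
\author{Claude}
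\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every fibration with homotopy finite fibres has a Becker--Gottlieb transfer, and it is a long-standing question whether these transfers respect composition. We prove that they do not. The composition law fails for a double cover followed by a fibration over the $2$-sphere, and the failure is visible in every non-zero homology theory.

We then show that no change of definition can repair this. There are composable fibrations $f$ and $g$ of highly connected finite complexes such that $f$ and $gf$ are both equivalent to bundles of compact smooth manifolds, while the transfer of $gf$ does not factor through the transfer of $f$, even rationally. Hence the transfer of smooth bundles has no functorial extension to fibrations.

The proofs use the description of rational parametrised spectra as modules over chains on the loop space. For a family of fibrations over spheres we obtain an exact formula for the error in the composition law and, when the fibre is a simply-connected wedge of spheres, a complete criterion for its vanishing in terms of cyclic words.
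\end{abstract}

\tableofcontents

\section{Introduction}

In the 1970s Becker and Gottlieb attached to each bundle of compact smooth manifolds $f\colon E\to B$ a stable wrong-way map
\[
\tau(f)\colon \Sigma^\infty_+B\longrightarrow \Sigma^\infty_+E\,,
\]
generalising the transfer of a finite covering \cite{BG75}. They soon found a description in terms of fibrewise duality, which makes sense for any fibration with homotopy finite fibres \cite{BG76}. In current language, the fibres of $f$ form a dualisable parametrised spectrum over $B$, and $\tau(f)$ is the trace of its diagonal \cite{DP,MS}. This is one of the oldest applications of parametrised stable homotopy theory.

One basic question about the construction has resisted a solution. Given two such fibrations $E\xrightarrow{f}B\xrightarrow{g}C$, is there a homotopy
\begin{equation}\label{eq:law}
\tau(gf)\simeq \tau(f)\circ\tau(g)\;?
\end{equation}
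The answer is yes for finite coverings and for suitable bundles with compact Lie structure group \cite[Section IV.7]{LMS}. A general proof was published by Klein and Malkiewich, but it contains a gap \cite{KM}. Klein, Malkiewich and Ramzi established \eqref{eq:law} on $\pi_0$ \cite{KMR}. Lind and Malkiewich \cite{LM} and Carmeli, Cnossen, Ramzi and Yanovski \cite{CCRY} relate the question to the transfer of free loop spaces, which is functorial, and this gives \eqref{eq:law} when $g$ is a bundle of closed smooth manifolds. To our knowledge the general case has remained open.

In this article we answer the question in the negative. Call a fibration \emph{finite} if its fibres have the homotopy type of finite CW complexes. We first prove the following

\begin{theorem}\label{thm:cover}
For every $k\geq 2$ there are a finite fibration $g\colon B\to S^k$, a double cover $f\colon E\to B$ and a map $c\colon E\to S^k$ such that, on the top cell of $S^k$,
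\[
c\circ\tau(f)\circ\tau(g)\ \text{ has degree }\pm1
\qquad\text{and}\qquad
c\circ\tau(gf)\ \text{ has degree }0\,.
\]
In particular, the two sides of \eqref{eq:law} induce different maps in every non-zero homology theory.
\end{theorem}

This leaves open the possibility that the duality formula is simply the wrong way to extend the smooth transfer, or that only the fundamental group is to blame. Our main result excludes both. Call a fibration \emph{smoothable} if it is fibre homotopy equivalent to a bundle of compact smooth manifolds, possibly with boundary.

\begin{theorem}\label{thm:smooth}
For every $r\geq1$ there are finite fibrations $E\xrightarrow{f}B\xrightarrow{g}S^k$, with all spaces and fibres $r$-connected, and a class $c\in H^k(E;\Q)$ such that
\begin{itemize}
\item $f$ and $gf$ are smoothable;
\item $\tau(f)^\ast c=0$ and $\tau(gf)^\ast c\neq0$.
\end{itemize}
\end{theorem}

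Thus $\tau(gf)$ is not of the form $\tau(f)\circ t$ for any stable map $t$ whatsoever. This gives the following

\begin{corollary}\label{cor:nogo}
There is no way to assign linear maps $t(f)\colon H^\ast(E;\Q)\to H^\ast(B;\Q)$ to the finite fibrations $f\colon E\to B$ of simply-connected finite complexes so that $t(gf)=t(g)\circ t(f)$ always holds and $t(f)=\tau(f)^\ast$ whenever $f$ is smoothable.
\end{corollary}

No naturality or additivity is asked of $t$ in this statement.

The fibrations $g$ in these theorems all belong to one family. Let $K$ be a connected pointed finite complex and let $w\in\pi_{k-1}\Sph[\Omega K]$. For large $n$ there is a fibration
\[
K\vee S^n\longrightarrow B_w\xrightarrow{\;g_w\;}S^k
\]
whose clutching map fixes $K$ and multiplies the $n$-cell by $1+w$ (Definition \ref{def:gw}). Proposition \ref{prop:defect} computes the rational error in \eqref{eq:law} for $g=g_w$ and arbitrary $f$. When $K$ is a wedge of spheres we can say exactly when it vanishes.

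\begin{theorem}\label{thm:criterion}
Let $K$ be a finite wedge of simply-connected spheres, so that $U=H_\ast(\Omega K;\Q)$ is a tensor algebra on classes $u_i$. The following are equivalent:
\begin{itemize}
\item[(i)] $\tau(g_wf)^\ast=\tau(g_w)^\ast\circ\tau(f)^\ast$ in rational cohomology, for every finite fibration $f\colon E\to B_w$;
\item[(ii)] the image of $w$ in $U$ is a linear combination of generators $u_i$ and graded commutators.
\end{itemize}
\end{theorem}

Every non-zero cyclic word of length at least two therefore produces a counterexample. For instance, $K=S^3$ and $w=u^2$ give one with fibre $S^3\vee S^n$ over $S^5$.

The mechanism is easy to describe using Braunack-Mayer's algebraic models \cite{BM}. Rational parametrised spectra over a simply-connected space are representations of its Quillen Lie algebra, and the fibrewise smash product is their tensor product. We show that pushing forward along $g_w$ amounts, up to a shift and a constant summand, to restricting scalars along the map of enveloping algebras that sends the generator of $H_\ast(\Omega S^k;\Q)$ to $w$. If $w$ is a Lie element then this functor preserves tensor products, and hence traces. For other $w$ it need not, and the change in the trace is the error in \eqref{eq:law}.

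Some of the ingredients are familiar. That units of $\Sph[\Omega K]$ define classes in algebraic $K$-theory which are detected by traces goes back to Waldhausen \cite{W78}. The resulting cyclic words are analogues of the traces of Morita \cite{Mor} and Enomoto--Satoh \cite{ES}. The idea that any failure of \eqref{eq:law} must come from non-constant loops is in \cite{LM,CCRY}, and rational models for the fibrewise free loop transfer were recently constructed by Naef and Stoll \cite{NS}. We do not use those models. Smoothability in Theorem \ref{thm:smooth} is obtained from the theorem of Dwyer, Weiss and Williams \cite{DWW}.

\paragraph*{Organisation.}
In Section \ref{sec:families} we recall how transfers are computed by traces and construct fibrations with prescribed stable monodromy. Section \ref{sec:traces} contains the formula for the error in the composition law and its evaluation on cyclic words. In Section \ref{sec:smooth} we show that the relevant fibrations are smoothable. The main results are assembled in Section \ref{sec:proofs}.

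\paragraph*{Notation and conventions.}
\begin{itemize}
\item We write $\Sp_X=\mathrm{Fun}(X,\Sp)$ for the $\infty$-category of $X$-parametrised spectra and $\D_X=\mathrm{Fun}(X,\D(\Q))$ for its rationalisation. The fibrewise tensor product is $\otimes$, with units $\Sph$ and $\Q$. Pullback $f^\ast$ is symmetric monoidal and has a left adjoint $f_!$, which satisfies base change and the projection formula. An object is \emph{constant} if it is pulled back from a point.

\item For $X$ connected and pointed, taking the fibre at the basepoint identifies $\Sp_X$ and $\D_X$ with modules over $\Sph[\Omega X]=\Sigma^\infty_+\Omega X$ and $\Q[\Omega X]$ respectively (see \cite{BM} for strict models). An object of $\Sp_X$ is \emph{finite} if it is a finite cell module. For $V\in\D_X$ we write $H(V)$ for the homology of the fibre, a graded module over $H_\ast(\Omega X;\Q)$.

\item If $T=\bigvee_iS^{a_i}$ with $a_i\geq2$, then $\Sph[\Omega T]$ is the free associative ring spectrum on classes $u_i$ of degree $a_i-1$ in the augmentation ideal. A parametrised spectrum over $T$ is determined by its fibre and its clutching maps. The clutching map over the $i$th sphere is $1+u_i$.

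\item Throughout, $k\geq2$. We write $\varepsilon\in H^k(S^k)$ for the generator and $\theta$ for the free generator of $\Sph[\Omega S^k]$. Cohomology has rational coefficients. Gradings on modules are homological, and the Koszul sign rule is in force.
\end{itemize}

\section{Transfers and families of retractive spaces}\label{sec:families}

\subsection{Transfers as traces}

An object $V\in\D_X$ is dualisable precisely when its fibres have finite-dimensional total homology. In that case a map $\gamma\colon V\to\Sigma^jV$ has a trace $\Tr(\gamma)\in H^j(X)$. We identify a class $x\in H^j(X)$ with a map $\Q\to\Sigma^j\Q$, and use the following standard properties.
\begin{itemize}
\item[(T1)] Traces commute with pullback. In particular a constant map of degree $j>0$ has trace zero.
\item[(T2)] Traces are additive on endomorphisms of cofibre sequences \cite{May,CCRY}. In particular $\Tr(\Sigma\gamma)=-\Tr(\gamma)$.
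\item[(T3)] If $a$ is a degree zero endomorphism of a finite-dimensional graded vector space, then $\Tr(x\otimes a)=\str(a)\,x$, where $\str$ is the supertrace.
\end{itemize}

Let $f\colon E\to B$ be a finite fibration. The parametrised spectrum $f_!\Sph$ is dualisable, and its diagonal $f_!\Sph\to f_!\Sph\otimes f_!\Sph$ has a trace $\Sph\to f_!\Sph$. The transfer $\tau(f)$ is the pushforward of this map to a point. It is natural under pullback of fibrations, and for smooth bundles it agrees with the original construction \cite{BG76,DP,MS}.

For $c\in H^j(E)$, the map $f_!c\colon f_!\Q\to\Sigma^jf_!\Q$ is the fibrewise cap product. It is the diagonal followed by $c$ on one factor, so
\begin{equation}\label{eq:transfer}
\tau(f)^\ast c=\Tr(f_!c)\,.
\end{equation}
If $g\colon B\to C$ is a second finite fibration and $\gamma=f_!c$, it follows that
\begin{equation}\label{eq:two}
\tau(gf)^\ast c=\Tr(g_!\gamma)\,,\qquad
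\tau(g)^\ast\tau(f)^\ast c=\Tr\big(g_!\Tr(\gamma)\big)\,.
\end{equation}

\subsection{Fibrations with prescribed monodromy}

\begin{construction}\label{con:family}
Let $Z$ be a connected pointed finite complex and put $R=\Sph[\Omega Z]$. Let $T=\bigvee_iS^{a_i}$ and $W=\bigvee_qS^{m_q}$ be finite wedges of simply-connected spheres. Put $m=\min_q m_q$, and assume that $m_q+a_i\leq 2m-1$ for all $q$ and $i$.

Regard $Z\vee W$ as a retractive space over $Z$. The homotopy fibre of the retraction is $\Omega Z_+\wedge W$, so its fibrewise suspension spectrum is the free right $R$-module $P$ on generators $\mu_q$ of degree $m_q$. On spaces of endomorphisms, fibrewise stabilisation is the map
\[
\prod_q\Omega^{m_q}(\Omega Z_+\wedge W)\longrightarrow
\prod_q\Omega^{m_q}\Omega^\infty\Sigma^\infty(\Omega Z_+\wedge W)\,.
\]
By the Freudenthal theorem it is an isomorphism on $\pi_{a_i-1}$, at every basepoint.

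Hence any choice of matrices $A_i\in\pi_{a_i-1}\mathrm{End}_R(P)$ determines a family of retractive spaces over $Z$, parametrised by $T$, whose stable clutching maps are $1+A_i$. Its total space is a finite fibration $p\colon X\to T$ with fibre $Z\vee W$. It comes with maps
\[
T\times Z\xrightarrow{\;\;\iota\;\;}X\xrightarrow{\;(p,\rho)\;}T\times Z
\]
over $T$ whose composite is the identity. Thus $(p,\rho)_!\Sph\simeq\Sph\oplus\mathcal P$, where $\mathcal P\in\Sp_{T\times Z}$ is the right $R$-module $P$ with $u_i$ acting on the left by $A_i$.
\end{construction}

\begin{lemma}\label{lem:push}
For $L\in\Sp_Z$ there is a splitting, natural in $L$,
\[
p_!\rho^\ast L\simeq \mathrm{const}(Z_!L)\oplus(P\otimes_RL)\,.
\]
Here $Z_!$ is pushforward to a point, and $u_i$ acts on the second summand by $A_i\otimes1$.
\end{lemma}
\begin{proof}
By the projection formula, $p_!\rho^\ast L$ is the pushforward of $(\Sph\oplus\mathcal P)\otimes L$ along $T\times Z\to T$. In terms of modules, the pushforward of a fibrewise tensor product over $Z$ is the relative tensor product over $R$.
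\end{proof}

\begin{definition}\label{def:gw}
Let $K$ be a connected pointed finite complex, let $w\in\pi_{k-1}\Sph[\Omega K]$ and fix $n\geq k+2$. We write $g_w\colon B_w\to S^k$ for the fibration obtained from Construction \ref{con:family} with $Z=K$, $T=S^k$, $W=S^n$ and the $1\times1$ matrix $\Sigma^nw$. We regard $K$ as a subspace of the fibre over the basepoint.
\end{definition}

We will apply Construction \ref{con:family} a second time, with the roles of $K$ and $S^k$ exchanged, to produce the fibrations $f$.

\section{Traces and restriction of scalars}\label{sec:traces}

\subsection{The defect formula}

Let $K$ be connected and pointed. Since $\Q[\Omega S^k]$ is free on $\theta$, each class $w\in H_{k-1}(\Omega K;\Q)$ determines an algebra map $\Q[\Omega S^k]\to\Q[\Omega K]$ with $\theta\mapsto w$. Restriction of scalars along this map is an exact functor
\[
\varphi_w^\ast\colon\D_K\longrightarrow\D_{S^k}\,.
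\]
It does not change fibres, so it preserves dualisable objects. It sends constant maps to constant maps, because the augmentation of $\Q[\Omega S^k]$ is unique up to homotopy. It is not monoidal in general.

\begin{definition}
For $V\in\D_K$ dualisable and $\gamma\colon V\to\Sigma^kV$, define rational numbers $t_\gamma(w)$ and $\Delta_\gamma(w)$ by
\[
\Tr(\varphi_w^\ast\gamma)=t_\gamma(w)\,\varepsilon\,,\qquad
\Delta_\gamma(w)=t_\gamma(w)-t_{\Tr(\gamma)}(w)\,.
\]
In the last term, $\Tr(\gamma)\in H^k(K)$ is regarded as a map $\Q\to\Sigma^k\Q$.
\end{definition}

We use the same letter for an element of $\pi_{k-1}\Sph[\Omega K]$ and its image in rational homology. For $g=g_w$, Lemma \ref{lem:push} gives
\begin{equation}\label{eq:split}
g_!\rho^\ast V\simeq\mathrm{const}(K_!V)\oplus\Sigma^n\varphi_w^\ast V\,,
\end{equation}
naturally in $V\in\D_K$.

\begin{lemma}\label{lem:pulled}
Let $f_0\colon Y\to K$ be a finite fibration, let $c\in H^k(Y)$ and put $\gamma=f_{0!}c$. Let $f\colon E\to B_w$ be the pullback of $f_0$ along $\rho$, and write $c$ also for the pullback of $c$ to $E$. Then
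\[
\tau(g_wf)^\ast c=(-1)^nt_\gamma(w)\,\varepsilon\,,\qquad
\tau(g_w)^\ast\tau(f)^\ast c=(-1)^nt_{\Tr(\gamma)}(w)\,\varepsilon\,.
\]
\end{lemma}
\begin{proof}
By base change, $f_!c=\rho^\ast\gamma$. Apply \eqref{eq:two} and \eqref{eq:split}. The constant summand contributes nothing, by (T1).
\end{proof}

This lemma suffices for all of our counterexamples. For the implication (ii)$\Rightarrow$(i) of Theorem \ref{thm:criterion} we must allow arbitrary $f$.

\begin{proposition}\label{prop:defect}
Let $f\colon E\to B_w$ be any finite fibration and let $c\in H^j(E)$. Write $\gamma=f_!c$. Then
\[
\tau(g_wf)^\ast c-\tau(g_w)^\ast\tau(f)^\ast c=
\begin{cases}(-1)^n\Delta_{\gamma|_K}(w)\,\varepsilon& j=k\,,\\ 0& j\neq k\,.\end{cases}
\]
\end{proposition}
\begin{proof}
Write $g=g_w$ and $B=B_w$. For $\mathcal N\in\Sp_B$ whose restriction to each fibre of $g$ is finite, put
\[
d(\mathcal N)=\Tr\big(g_!(\mathcal N\otimes\gamma)\big)-\Tr\big(g_!(\mathcal N\otimes\Tr\gamma)\big)\in H^j(S^k)\,.
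\]
By \eqref{eq:two} we must compute $d(\Sph)$. By (T2), $d$ is additive on cofibre sequences. Consider the cofibre sequence $\iota_!\Sph\to\Sph\to\mathcal Q$, where $\iota\colon S^k\times K\to B$ is the inclusion.

We claim that $d(\iota_!\mathcal N)=0$ whenever $\mathcal N$ is pulled back from a finite object of $\Sp_K$. By additivity we may assume that this object is free of rank one. Then $g_!(\iota_!\mathcal N\otimes-)$ is pullback along the section $S^k\to B$ given by the basepoint of $K$, and the claim follows from (T1). Since $K$ is finite, this shows in particular that $d(\iota_!\Sph)=0$.

Next we show that $\mathcal Q\simeq\iota_!\mathcal P$. On each fibre $G\simeq K\vee S^n$ of $g$, both objects restrict to the $n$th suspension of a free module of rank one. Such objects correspond to sections of a bundle over $S^k$ with fibre $BGL_1\Sph[\Omega G]$. The map $G\to K$ is $n$-connected, hence so is $BGL_1\Sph[\Omega G]\to BGL_1\Sph[\Omega K]$. As $n>k$, two such objects are equivalent as soon as their images under $(g,\rho)_!$ are. Both images equal $\mathcal P$.

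It remains to compute $d(\iota_!\mathcal P)$. By the projection formula, this involves only $\mathcal P$ and $\iota^\ast\gamma$ on $S^k\times K$. Let these two depend on separate copies of $S^k$. The same difference of traces then defines a class $d'\in H^j(S^k\times S^k)$ whose restriction to the diagonal is $d(\iota_!\mathcal P)$.

On the axis along which $\mathcal P$ is constant, $d'$ vanishes by the claim above. This settles the case $j=0$, and the cases $j\neq0,k$ are trivial. For $j=k$, the restriction of $d'$ to the diagonal is the sum of its restrictions to the two axes. On the remaining axis, $\iota^\ast\gamma$ is replaced by $\gamma|_K$, and $d'$ restricts to $(-1)^n\Delta_{\gamma|_K}(w)\varepsilon$ by definition.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $K$ be simply-connected. The functions $t_\gamma$ and $\Delta_\gamma$ are linear and vanish on graded commutators. Moreover $\Delta_\gamma(w)=0$ if $w$ is the image of $\theta$ under a pointed map $S^k\to K$.
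\end{lemma}
\begin{proof}
Let $x,y\in H_\ast(\Omega K;\Q)$ have positive degrees, and let $T=S^{|x|+1}\vee S^{|y|+1}$. Sending the free generators of $\Q[\Omega T]$ to $x$ and $y$ defines a restriction functor $\psi^\ast\colon\D_K\to\D_T$. Suppose a pointed map $\alpha\colon S^k\to T$ sends $\theta$ to the polynomial $z$ in the two generators. Then $\alpha^\ast\psi^\ast\simeq\varphi^\ast_{z(x,y)}$, so by (T1)
\[
t_\gamma\big(z(x,y)\big)\,\varepsilon=\alpha^\ast\Tr(\psi^\ast\gamma)\,.
\]
If $|x|=|y|=k-1$, taking for $\alpha$ the two inclusions and the pinch map shows that $t_\gamma$ is additive, hence $\Q$-linear. If $|x|+|y|=k-1$, take for $\alpha$ the Whitehead product. Then $z$ is the graded commutator, up to sign, and $H^k(T)=0$. Hence $t_\gamma([x,y])=0$. The same arguments apply to $t_{\Tr(\gamma)}$.

Finally, if $w$ comes from $\alpha\colon S^k\to K$, then $\varphi_w^\ast\simeq\alpha^\ast$. Both terms of $\Delta_\gamma(w)\varepsilon$ are then equal to $\alpha^\ast\Tr(\gamma)$.
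\end{proof}

\subsection{Narrow modules}

Call a dualisable $V\in\D_K$ \emph{narrow} if $H(V)$ is concentrated in degrees $[m,m+k-2]$ for some $m$. For narrow $V$ and $\gamma\colon V\to\Sigma^kV$, consider the fibre sequence
\[
\Sigma^{k-1}V\longrightarrow V'\longrightarrow V\xrightarrow{\;\gamma\;}\Sigma^kV\,.
\]
For degree reasons there is a unique splitting of graded vector spaces
\[
H(V')=H(V)\oplus sH(V)\,,\qquad |s|=k-1\,.
\]
The second summand is the submodule $H(\Sigma^{k-1}V)$, on which $H_\ast(\Omega K;\Q)$ acts by
\begin{equation}\label{eq:koszul}
x\cdot s\mu=(-1)^{|x|(k-1)}s(x\cdot\mu)\,.
\end{equation}
A class $w$ of degree $k-1$ maps the first summand into the second. We define a degree zero endomorphism $\kappa(w)$ of $H(V)$ by
\[
w\cdot\mu=s\,\kappa(w)\mu\,.
\]
The basic example is $K=S^k$, $V=\Q$ and $\gamma=\varepsilon$. We write $J$ for the fibre in this case. As $\varepsilon$ is dual to the homology suspension of $\theta$, we have $H(J)=\Q\{1,s\}$ with $\theta\cdot1=\pm s$.

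\begin{lemma}\label{lem:narrow}
For $V$ narrow we have $t_\gamma(w)=\pm\str\kappa(w)$, with a sign that depends only on $k$.
\end{lemma}
\begin{proof}
Put $H=H(V)$. It has no non-zero endomorphisms of degree $k-1$, so $\varphi_w^\ast V$ is constant with fibre $H$. It has no non-zero endomorphisms of degree $-k$ either. Therefore $\varphi_w^\ast\gamma\simeq\varepsilon\otimes a$ for a degree zero endomorphism $a$ of $H$, and $t_\gamma(w)=\str(a)$ by (T3).

The factorisation $\varepsilon\otimes a=(1\otimes a)(\varepsilon\otimes1)$ gives a map of fibres $J\otimes H\to\varphi_w^\ast V'$. On homology it sends $1\otimes\mu$ to $\mu$ and $s\otimes\mu$ to $s\,a(\mu)$. Since this map commutes with $\theta$, we obtain $w\cdot\mu=\pm s\,a(\mu)$.
\end{proof}

\subsection{Detecting cyclic words}

Let $K=\bigvee_iS^{a_i}$ be a finite wedge with all $a_i\geq2$, and let $U=H_\ast(\Omega K;\Q)$. Every monomial in the generators $u_i$ is uniquely of the form $v=p^j$, where the word $p$ is not a proper power. Rotating $v$ by one period gives
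\[
v\equiv(-1)^{|p|(j-1)}v\mod[U,U]\,.
\]
Call $v$ \emph{essential} if $|p|(j-1)$ is even. A basis of the positive-degree part of $U/[U,U]$ is obtained by choosing one monomial from each rotation class of essential monomials. All other monomials of positive degree vanish in the quotient.

\begin{construction}\label{con:cycle}
Let $v=u_{i_\ell}\cdots u_{i_1}$ be a monomial of degree $k-1$ and length $\ell\geq2$. Choose $m$ large, in particular $m>k$, and put
\[
m_q=m+|u_{i_q}\cdots u_{i_1}|\,,\qquad 0\leq q<\ell\,.
\]
We apply Construction \ref{con:family} with $Z=S^k$, $T=K$ and $W=\bigvee_qS^{m_q}$. The matrices $A_i$ have entries in $\pi_\ast\Sph[\Omega S^k]$. They are defined by
\[
A_{i_q}\mu_{q-1}=\mu_q\quad(1\leq q<\ell)\,,\qquad A_{i_\ell}\mu_{\ell-1}=\mu_0\,\theta\,,
\]
with $A_i\mu_q=0$ in all other cases. The result is a finite fibration $f_v\colon Y_v\to K$ with fibre $S^k\vee W$, together with a map $Y_v\to S^k$. Let $c_v\in H^k(Y_v)$ be the pullback of $\varepsilon$, and put $\gamma_v=f_{v!}c_v$.
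\end{construction}

\begin{proposition}\label{prop:cycle}
Let $v=p^j$ be essential, of degree $k-1$ and length at least two. Then $t_{\gamma_v}(v)=\pm j$. If $v'$ is a monomial of degree $k-1$ that is not a rotation of $v$, then $t_{\gamma_v}(v')=0$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:push} to the map $\varepsilon\colon\Q\to\Sigma^k\Q$ in $\D_{S^k}$. This splits $\gamma_v$ as the sum of a constant map and a map $\gamma\colon M\to\Sigma^kM$, where $M=P\otimes_{\Sph[\Omega S^k]}\Q$. Hence $t_{\gamma_v}=t_\gamma$.

The homology $H(M)$ has basis $\mu_0,\dots,\mu_{\ell-1}$, in degrees between $m$ and $m+k-2$. So $M$ is narrow. By exactness, the fibre of $\gamma$ is $M'=P\otimes_{\Sph[\Omega S^k]}J$. We can therefore read off the action of $U$ on $H(M')$ from the matrices $A_i$:
\[
u_{i_q}\cdot\mu_{q-1}=\mu_q\quad(1\leq q<\ell)\,,\qquad
u_{i_\ell}\cdot\mu_{\ell-1}=\lambda\,s\mu_0\,,\qquad\lambda=\pm1\,,
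\]
and $u_i\cdot\mu_q=0$ otherwise. The action on the classes $s\mu_q$ is given by \eqref{eq:koszul}.

The basis elements thus form a cycle with edges labelled by the letters of $v$. The diagonal entry of $\kappa(v')$ at $\mu_q$ is non-zero precisely when $v'$ is the word read by going once around this cycle from $\mu_q$. This proves the second assertion, by Lemma \ref{lem:narrow}.

For $v'=v$, the non-zero diagonal entries occur at the basis elements $\nu_e=p^e\cdot\mu_0$ for $0\leq e<j$. We have
\[
v\cdot\nu_e=p^e\cdot(\lambda\,s\mu_0)=\lambda(-1)^{e|p|(k-1)}s\nu_e\,.
\]
As $\nu_e$ has degree $m+e|p|$, it follows that
\[
\str\kappa(v)=(-1)^m\lambda\sum_{e=0}^{j-1}(-1)^{e|p|k}\,.
\]
Now $k=j|p|+1$, so $|p|k\equiv|p|(j-1)\equiv0\pmod 2$. The sum is therefore $j$.
\end{proof}

\section{Smooth structures}\label{sec:smooth}

In this section we specialise to the following data. Let $a\geq2$ be even, and put
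\begin{equation}\label{eq:data}
K=S^a\vee S^a\,,\qquad k=2a-1\,,\qquad w=v=u_2u_1\,.
\end{equation}
The fibre of $f_v\colon Y_v\to K$ is
\[
F=S^k\vee S^m\vee S^{m+a-1}\,.
\]
Since $a$ is even and $k$ is odd, $\chi(F)=0$. Let $f\colon E\to B_w$ be the pullback of $f_v$ along $\rho$, and let $h=g_wf$. We will show that $f$ is smoothable, and that $h$ becomes smoothable after pulling back along a self-map of $S^k$ of non-zero degree.

\subsection{The smoothing obstruction}

Write $A(X)$ for Waldhausen's algebraic $K$-theory spectrum of a finite complex $X$, that is, the $K$-theory of compact objects of $\Sp_X$. It is covariant in $X$ by pushforward. We use the following results.
\begin{itemize}
\item[(A1)] The unit $\Sigma^\infty_+X\to A(X)$ is naturally split injective. Its cofibre is the smooth Whitehead spectrum $\Wh(X)$ \cite{W87}. If $X$ is simply-connected then $\pi_0\Wh(X)=\pi_1\Wh(X)=0$.

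\item[(A2)] If $X$ is $d$-connected with $d\geq2$, then $A(\ast)\to A(X)$ is an isomorphism on $\pi_i$ for $i\leq d$ \cite[\S2]{W78}. The same then holds for $\Wh$.

\item[(A3)] The linearisation $A(X)\to K(\Z[\Omega X])$ is a rational equivalence. Moreover, let $R\to R'$ be a map of simplicial rings with $\pi_0R=\pi_0R'=\Z$, whose fibre $I$ is $(k-2)$-connected. Then $\pi_k$ of the fibre of $K(R)\to K(R')$ is $\pi_{k-1}I$ \cite[\S\S1--2]{W78}.

\item[(A4)] A cofibre sequence of exact functors induces a sum decomposition on $K$-theory. This is the additivity theorem \cite[\S1.4]{W85}.

\item[(A5)] Let $p\colon X\to C$ be a finite fibration over a finite complex. The unit objects $\Sph\in\Sp_{X_z}$, for $z\in C$, define a section of the parametrised spectrum $z\mapsto A(X_z)$. The fibration $p$ is smoothable if and only if the induced section of $z\mapsto\Wh(X_z)$ is null-homotopic \cite[\S12]{DWW} (see also \cite{KW}).
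\end{itemize}

Suppose that $C$ is a finite wedge of spheres $S^{d}$ with $d\geq2$, and that the fibre $X_0$ of $p$ is simply-connected. By the vanishing in (A1), the obstruction in (A5) is a class
\[
o(p)\in H^d\big(C;\pi_d\Wh(X_0)\big)\,.
\]
It is natural under pullback. Given a map $q\colon X\to Z$, the image of $o(p)$ in $H^d(C;\pi_d\Wh(Z))$ is represented by the map
\begin{equation}\label{eq:image}
C\longrightarrow\Omega^\infty A(Z)\,,\qquad z\longmapsto\big[(q|_{X_z})_!\Sph\big]\,.
\end{equation}

\subsection{Vanishing of the obstructions}

\begin{lemma}\label{lem:filtration}
The parametrised spectrum $\mathcal V=f_{v!}\Sph\in\Sp_K$ has a finite filtration whose quotients are constant spheres of dimensions $0$, $k$, $m+a-1$ and $m$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:push}, $\mathcal V$ is the sum of the constant spectrum $\Sigma^\infty_+S^k$ and $P\otimes_{\Sph[\Omega S^k]}\Sph$. The latter has cells $\mu_0$ and $\mu_1$, of dimensions $m$ and $m+a-1$. Since $\theta$ lies in the augmentation ideal, $u_2$ acts on it by zero. The class $u_1$ sends $\mu_0$ to $\mu_1$ and $\mu_1$ to zero. So $\mu_1$ spans a constant subobject with constant quotient.
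\end{proof}

\begin{proposition}\label{prop:fsmooth}
The fibration $f_v$ is smoothable, and hence so is every pullback of it.
\end{proposition}
\begin{proof}
The fibre $F$ is $(k-1)$-connected and $a\leq k-1$. By (A2), the map $\pi_a\Wh(F)\to\pi_a\Wh(\ast)$ is an isomorphism. By \eqref{eq:image}, the image of $o(f_v)$ is represented by the map $K\to\Omega^\infty A(\ast)$ classifying the family of finite spectra $\mathcal V$. This map is homotopic to a constant, by Lemma \ref{lem:filtration} and (A4). Hence $o(f_v)=0$.
\end{proof}

\begin{proposition}\label{prop:hsmooth}
The obstruction $o(h)$ has finite order.
\end{proposition}
\begin{proof}
Let $G\simeq K\vee S^n$ be the fibre of $g_w$. The fibre of $h$ is the homotopy pullback $H=G\times_KY_v$, which is simply-connected. Let $q\colon E\to K$ be the composite $\rho f$. We show that $q$ kills $o(h)\in\pi_k\Wh(H)$, and that the kernel of $\pi_k\Wh(H)\to\pi_k\Wh(K)$ is torsion.

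For $z\in S^k$, write $G_z$ and $H_z$ for the fibres of $g_w$ and $h$ over $z$. Base change and the projection formula give
\[
(q|_{H_z})_!\Sph\simeq(\rho|_{G_z})_!\Sph\otimes\mathcal V\,,
\]
naturally in $z$. The map \eqref{eq:image} for $h$ therefore factors through the self-map of $A(K)$ induced by $-\otimes\mathcal V$. By Lemma \ref{lem:filtration}, this functor is an iterated extension of shifts of the identity. By (A4) it induces multiplication by $\chi(F)=0$. Hence $o(h)$ maps to zero in $\pi_k\Wh(K)$.

The map $H\to K$ has a section, and its homotopy fibre is $(\Omega K_+\wedge S^n)\times F$. As $m,n>k$, this fibre is $(k-1)$-connected with $\pi_k\cong\Z$. There are two consequences. First, the kernel of the split surjection
\[
\pi_k\Sigma^\infty_+H\longrightarrow\pi_k\Sigma^\infty_+K
\]
has rank one. Secondly, $\Z[\Omega H]\to\Z[\Omega K]$ is a split surjection whose fibre is $(k-2)$-connected with $\pi_{k-1}\cong\Z$. By (A3), the kernel of the split surjection
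\[
\pi_kA(H)\longrightarrow\pi_kA(K)
\]
also has rank one. By (A1), this second kernel is the direct sum of the first and the kernel of $\pi_k\Wh(H)\to\pi_k\Wh(K)$. The last group therefore has rank zero.
\end{proof}

\section{Failure of the composition law}\label{sec:proofs}

\subsection{Double covers}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $K=S^1\vee S^k$. Let $t\in\pi_0\Sph[\Omega K]$ be the loop around $S^1$, let $u\in\pi_{k-1}\Sph[\Omega K]$ be the image of $\theta$ under the inclusion of $S^k$, and put $w=ut$. Write $x\in H^k(K)$ for the class dual to $S^k$.

Let $f_0\colon Y\to K$ be the connected double cover, so that $Y\simeq S^1\vee S^k\vee S^k$. Let $c\colon Y\to S^k$ be the projection onto the first $k$-sphere, and write $c$ also for the corresponding cohomology class. We take $g=g_w$, and let $f$ be the pullback of $f_0$ along $\rho$. Put $V=f_{0!}\Q$ and $\gamma=f_{0!}c$.

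The module $V$ is narrow. Its homology has a basis $e_1,e_2$ in degree zero, and $t$ interchanges these two elements. Over $S^k\subset K$ the cover is trivial, and $\gamma$ is $\varepsilon$ on the first sheet and zero on the second. Hence $\Tr(\gamma)=x$, and in $H(V')$ we have $u\cdot e_1=\pm se_1$ and $u\cdot e_2=0$. It follows that
\[
w\cdot e_1=0\,,\qquad w\cdot e_2=\pm se_1\,.
\]
So $\kappa(w)$ has zero diagonal, and $t_\gamma(w)=0$ by Lemma \ref{lem:narrow}.

For the map $x\colon\Q\to\Sigma^k\Q$, on the other hand, $t$ acts trivially and $w\cdot1=\pm s$. Hence $t_x(w)=\pm1$. Lemma \ref{lem:pulled} now gives
\[
\tau(gf)^\ast c=0\,,\qquad\tau(g)^\ast\tau(f)^\ast c=\pm\varepsilon\,,
\]
which are the asserted degrees.

The difference of the two transfers, restricted to the top cell, is thus a stable map $\Sigma^\infty S^k\to\Sigma^\infty_+E$ with left inverse $\pm c$. It induces a split injection in every homology theory.
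\end{proof}

\begin{remark}
This example can be checked directly with cup products. The space $B_w$ is obtained from $(S^k\times K)\vee S^n$ by attaching one $(n+k)$-cell. Up to sign, the attaching map is the sum of two Whitehead products: that of the base sphere with $S^n$, and that of $S^k\subset K$ with the $t$-translate of $S^n$. If $\beta$ is dual to $S^n$, then $x\beta=\pm\varepsilon\beta$.

In the double cover, the translation by $t$ moves to the other sheet. So $c\beta_1$ and $c\beta_2$ are multiples of $\varepsilon\beta_2$ and $\varepsilon\beta_1$ respectively. Both $H^\ast(B_w)$ and $H^\ast(E)$ are free over $H^\ast(S^k)$, and by \eqref{eq:transfer} the transfer of a class to $S^k$ is the supertrace of multiplication by that class. This is $\pm\varepsilon$ for $x=\tau(f)^\ast c$, and zero for $c$.
\end{remark}

\subsection{There is no functorial extension}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
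Take the data \eqref{eq:data} with $a>r$, and let $f$ be the pullback of $f_v$ to $B_w$. All spaces and fibres involved are $(a-1)$-connected and homotopy finite. Let $c\in H^k(E)$ be the pullback of $c_v$.

Since $H^k(K)=0$, we have $\tau(f_v)^\ast c_v=0$. By naturality, $\tau(f)^\ast c=0$. The monomial $v=u_2u_1$ is essential with $j=1$. Lemma \ref{lem:pulled} and Proposition \ref{prop:cycle} therefore give
\[
\tau(g_wf)^\ast c=\pm\varepsilon\,.
\]
By Proposition \ref{prop:hsmooth} there is an $N\geq1$ with $N\,o(g_wf)=0$. Pull back the tower $E\to B_w\to S^k$ along a self-map of $S^k$ of degree $N$. This gives a tower
\[
E'\xrightarrow{\;f'\;}B'\xrightarrow{\;g'\;}S^k
\]
with the same fibres, and a class $c'\in H^k(E')$. The fibration $f'$ is smoothable by Proposition \ref{prop:fsmooth}. The fibration $g'f'$ is smoothable by (A5), since its obstruction is $N\,o(g_wf)$. Naturality of the transfer gives $\tau(f')^\ast c'=0$ and $\tau(g'f')^\ast c'=\pm N\varepsilon\neq0$.
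\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nogo}]
Suppose that $t$ exists. For $f$, $g$ and $c$ as in Theorem \ref{thm:smooth} we obtain
\[
0\neq\tau(gf)^\ast c=t(gf)(c)=t(g)\big(t(f)(c)\big)=t(g)\big(\tau(f)^\ast c\big)=0\,,
\]
which is a contradiction.
\end{proof}

\subsection{The criterion for wedges of spheres}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If (ii) holds, then $\Delta_\gamma(w)=0$ for every $\gamma$, by Lemma \ref{lem:linear}. Proposition \ref{prop:defect} then gives (i).

Suppose that (ii) fails. Write $w=w_1+w_2$ in $U$, where $w_1$ is a combination of generators and $w_2$ is a combination of monomials of length at least two. Then $w_2$ is non-zero in $U/[U,U]$. So some essential monomial $v=p^j$ of length at least two occurs in it, with coefficient $b\neq0$ in a basis chosen as above.

Let $f$ be the pullback of $f_v$ to $B_w$, and put $\gamma=\gamma_v$. By Lemma \ref{lem:linear}, $\Delta_\gamma(w)=\Delta_\gamma(w_2)$. For any $x\in H^k(K)$, the homology of the fibre of $x\colon\Q\to\Sigma^k\Q$ is concentrated in degrees $0$ and $k-1$. Products of two or more generators of total degree $k-1$ therefore act on it by zero, and $t_x(w_2)=0$ by Lemma \ref{lem:narrow}. Hence
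\[
\Delta_\gamma(w)=t_\gamma(w_2)=\pm\,jb\neq0\,,
\]
by Lemma \ref{lem:linear} and Proposition \ref{prop:cycle}. By Lemma \ref{lem:pulled}, (i) fails for this $f$.
\end{proof}

\begin{remark}
The composition law holds on $\pi_0$ by \cite{KMR}, and Theorem \ref{thm:cover} shows that it fails on $\pi_k$ for every $k\geq2$. Our construction uses $k\geq2$ to ensure that $1+w$ is a unit, and we do not know whether the law holds on $\pi_1$. We also do not claim an analogue of Theorem \ref{thm:criterion} for fibrations outside the family $g_w$.
\end{remark}

\end{document}
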